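\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,parskip}
\usepackage[all]{xy}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HZ}{\mathbf{H}}
\newcommand{\MGL}{\mathbf{MGL}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\pur}{\mathfrak{p}}
\newcommand{\et}{\text{\'et}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
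\newtheorem{prop}[thm]{Proposition}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introchow}{Corollary \ref{cor:chow}}
\newtheorem*{introdual}{Theorem \ref{thm:duality}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[Absolute purity for the motivic sphere spectrum]{Absolute purity for the motivic sphere spectrum away from the residue characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the motivic sphere spectrum satisfies absolute purity once the residue characteristics are inverted. This is the prime-to-characteristic part of a conjecture of D\'eglise, and the motivic counterpart of Gabber's theorem in \'etale cohomology. The proof descends the statement from motivic cohomology to the $\eta$-completion, and then shows that completing loses nothing. The same methods give constructibility and Grothendieck duality for motivic spectra over excellent Dedekind schemes, again away from the residue characteristics.
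\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $i\colon Z\to X$ be a closed immersion of regular schemes with normal bundle $N$, and let $\one_X$ be the motivic sphere spectrum over $X$. The fundamental class of $i$ is a map
\begin{equation}\label{eq:purity}
\Th(-N)\longrightarrow i^!\one_X
\end{equation}
in the stable motivic homotopy category $\SH(Z)$. It compares the cohomology of $Z$ with the cohomology of $X$ with supports in $Z$. The corresponding map in \'etale cohomology with coefficients in $\Z/n$, for $n$ invertible on $X$, is an isomorphism. This is Grothendieck's absolute purity conjecture, proved by Gabber \cite{Fuj02,Rio14}. D\'eglise has conjectured that \eqref{eq:purity} is an equivalence, and likewise its analog for algebraic cobordism $\MGL$ \cite{Deg18}; see also \cite[Sec.~4.3]{DJK21}.

For schemes that are smooth over a common base this is the purity theorem of Morel and Voevodsky \cite{MV99}, and the case of equal characteristic follows by a limit argument \cite[App.~C]{DFJK21}. In mixed characteristic, absolute purity is known for algebraic $K$-theory and rational motivic cohomology \cite{CD19}, for Hermitian $K$-theory \cite{DFJK21,CHN}, and for \'etale motives \cite{CD16}. Spitzweck treats motivic cohomology at a closed point of a Dedekind scheme \cite{Spi18}. For the sphere and a general regular pair, the best result that we know of is the theorem of D\'eglise--Fasel--Jin--Khan that \eqref{eq:purity} is a rational equivalence \cite{DFJK21}. We show that only the residue characteristics need to be inverted, just as in Gabber's theorem.

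\begin{intromain}
Let $i\colon Z\to X$ be a closed immersion of regular schemes, and let $\Lambda\subseteq\Q$ be a subring in which every positive residue characteristic of $Z$ is invertible. Then
\[
\Th(-N)\otimes i^*E\longrightarrow i^!E
\]
is an equivalence with $\Lambda$-coefficients for every cellular $E\in\SH(X)$. In particular this holds for $E=\one_X$ and for $E=\MGL$.
\end{intromain}

For schemes over $\Z_{(p)}$ one can take $\Lambda=\Z[1/p]$. One consequence is that the motivic cohomology of a regular model is computed by algebraic cycles, however singular the special fiber is.

\begin{introchow}
Let $X$ be regular and quasi-projective over a discrete valuation ring of mixed characteristic $(0,p)$. Then $H^{a,b}(X,\Z[1/p])\cong \CH^b(X,2b-a)[1/p]$.
\end{introchow}

Our strategy comes from Heard's work on the homotopy limit problem \cite{Hea}. The map $\KQ\to\KGL$ from Hermitian to algebraic $K$-theory is not faithful, but Heard observes that descent along it recovers exactly the $\eta$-complete modules. A question about the unoriented theory then splits into a question about the oriented theory and a question of completeness. We divide absolute purity in the same way, using the unit map from the sphere to motivic cohomology in place of $\KQ\to\KGL$.

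The oriented half follows Gabber's second proof of \'etale purity \cite{Rio14}, which exhibits the fundamental class of a regular scheme as a retract of that of an alteration. This argument does not apply to the sphere, because the trace map of an alteration is twisted by a Thom spectrum. An orientation removes the twist, and descent then shows that the cofiber of the fundamental class has trivial $\eta$-completion at each point. For the other half we use Levine's convergence theorem \cite{Lev13}, which gives completeness for compact objects. We therefore have to know that the cofiber is compact, and this is part of our second result.

\begin{introdual}
Let $S$ be an excellent connected regular scheme of dimension at most one whose function field has characteristic zero, and let $\ell$ be a prime invertible on $S$. On schemes $f\colon X\to S$ of finite type, the six operations preserve the compact objects of $\SH(-)_{(\ell)}$, and $f^!\one_S$ is a dualizing object.
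\end{introdual}

This was known over fields, with the characteristic inverted \cite{Ayo07,BD17,EK20}, and with rational coefficients \cite{CD19,DFJK21}. The missing input in mixed characteristic is purity for the regular schemes that Gabber's alteration theorem produces. We prove it first for discrete valuation rings, again by descent and completeness, using a rigidity theorem of Bachmann and {\O}stv\ae{}r \cite{BO22}. We then pass to higher dimensions by a toric argument.

\begin{rem}
D\'eglise's conjecture is stated with integral coefficients. We do not prove its $p$-primary part at points of characteristic $p$. Both the alterations and the rigidity theorem that we use require a prime that is invertible on the scheme.
\end{rem}

\subsection*{Conventions}
Schemes are Noetherian, separated, and of finite Krull dimension. We work with stable $\infty$-categories, and write $\map$ for mapping spectra and $\iHom$ for internal Homs. We fix a prime $\ell$. Except in Theorem~\ref{thm:main} and Corollary~\ref{cor:chow}, \emph{all schemes are $\Z[1/\ell]$-schemes and all motivic spectra are localized at $\ell$}. Thus $\SH(X)$ means $\SH(X)_{(\ell)}$, and compactness refers to this category.

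\section{Background}
This section collects the facts about motivic spectra and fundamental classes on which the proofs rest.

\subsection{Motivic spectra}
We use the six operations on $\SH$ as developed in \cite{Ayo07,CD19}. A motivic spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the spheres $S^{a,b}$. The following facts are standard.
\begin{enumerate}[(F1)]
\item The functors $f^*$, $f_!$ and $\otimes$ preserve compact objects \cite[Sec.~4.2]{CD19}. Hence $f_*$ and $f^!$ preserve colimits.
\item If $X$ is a cofiltered limit of schemes $X_\lambda$ along affine maps, then the category of compact objects of $\SH(X)$ is the colimit of those of the $\SH(X_\lambda)$ \cite[App.~C]{Hoy14}.
\item The functors $x^*\colon\SH(X)\to\SH(k(x))$, for $x\in X$, are jointly conservative \cite[Prop.~B.3]{BH21}.
\item A purely inseparable field extension induces an equivalence on $\SH$, since the characteristic has been inverted \cite{EK20}.
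\end{enumerate}

For $M\in\SH(X)$ and an $X$-scheme $T$, let $\Gamma(T,M)$ be the graded spectrum given in weight $n$ by $\map_{\SH(T)}(\one,\Gm^{\otimes n}\otimes M_T)$. The Hopf map $\eta\colon\Gm\to\one$ acts on it, lowering the weight by one. A graded spectrum $\Gamma$ with such an action is \emph{$\eta$-complete} if
\[
\varprojlim\,(\cdots\xrightarrow{\eta}\Gamma_{n+1}\xrightarrow{\eta}\Gamma_n)\simeq0 .
\]
This condition is preserved by limits, cofibers and retracts. If $\Gamma$ is $\eta$-complete and $\eta$ acts invertibly on it, then $\Gamma\simeq0$.

Let $k$ be a field, and call the function field of a smooth connected $k$-scheme a \emph{test field}. We need the following results of Morel \cite{Mor05,Mor12}; see also \cite[Sec.~2]{Hoy15}.
\begin{enumerate}[(F1)]\setcounter{enumi}{4}
\item An object $M\in\SH(k)$ is $n$-connective for the homotopy $t$-structure if and only if $\Gamma(F,M)$ is $n$-connective for every test field $F$, and it is zero if and only if all $\Gamma(F,M)$ are zero. Connective objects are preserved by tensor products and base change, and compact objects are bounded below. The sphere is connective, with $\pi_0\Gamma(k,\one)\cong K_*^{MW}(k)_{(\ell)}$. The maps $\Gamma(F,M)\to\Gamma(F(t),M)$ are injective on homotopy groups, so base change along a purely transcendental extension is conservative.
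\end{enumerate}

Finally, let $\HZ$ be Spitzweck's motivic cohomology spectrum \cite{Spi18}, pulled back from $\Spec\Z$, and write $H^{a,b}$ for the theory that it represents.
\begin{enumerate}[(F1)]\setcounter{enumi}{5}
\item The ring spectrum $\HZ$ is oriented, and over a field it is Voevodsky's spectrum. On smooth schemes over a Dedekind domain of mixed characteristic it represents the Bloch--Levine cycle complexes. Under our conventions on $\ell$ it is cellular, and there are natural multiplicative maps $H^{a,b}(X,\Z/\ell)\to H^a_{\et}(X,\mu_\ell^{\otimes b})$ \cite{Spi18}. For a field these maps are isomorphisms when $a\le b$ \cite{Voe11}, and the source vanishes when $a>b$.
\end{enumerate}

\subsection{Fundamental classes}
By an \emph{lci morphism} we mean a regular closed immersion followed by a smooth quasi-projective morphism. For such an $f\colon X\to S$, with cotangent complex $L_f$, D\'eglise--Jin--Khan \cite{DJK21} construct a fundamental class
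\[
\gamma_f\colon f_!\Th(L_f)\longrightarrow\one_S ,
\]
which is compatible with composition and with Tor-independent base change. For $M\in\SH(S)$, the map $\gamma_f\otimes M$ is adjoint to a natural map
\[
\pur_f(M)\colon\Th(L_f)\otimes f^*M\longrightarrow f^!M .
\]
If $f$ is smooth, this is the usual purity equivalence.

\begin{defn}
We write $\Delta_f(M)$ for the cofiber of $\pur_f(M)$, and set $\Delta_f=\Delta_f(\one)$. We say that $f$ is \emph{pure}, or that $X$ is \emph{pure over $S$}, if $\Delta_f\simeq0$.
\end{defn}

\begin{lem}\label{lem:formal}
Let $g\colon Y\to X$, $f\colon X\to S$ and $fg$ be lci, and let $i\colon Z\to X$ be a regular closed immersion.
\begin{enumerate}
\item There is a cofiber sequence $\Delta_g\otimes g^*\Th(L_f)\to\Delta_{fg}\to g^!\Delta_f$.
\item If $E$ is cellular, then $\Delta_f(E)\simeq\Delta_f\otimes f^*E$.
\item Let $m\colon X'\to X$ be Tor-independent of $i$, and let $i'\colon Z'\to X'$ and $n\colon Z'\to Z$ be the base changes. If $m$ is proper, then $n_*\Delta_{i'}(M')\simeq\Delta_i(m_*M')$. If $m$ is smooth, or a cofiltered limit of smooth morphisms along affine maps, then $n^*\Delta_i(M)\simeq\Delta_{i'}(m^*M)$.
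\item Suppose that $X$ is a cofiltered limit of schemes $X_\lambda$ along affine maps. Let $i_\lambda\colon Z_\lambda\to X_\lambda$ be regular closed immersions whose base changes to the later $X_\mu$ and to $X$ are Tor-independent and equal to $i_\mu$ and $i$. If every $i_\lambda$ is pure, then so is $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Compatibility with composition says that $\pur_{fg}(\one)=g^!\pur_f(\one)\circ\pur_g(\Th(L_f))$. Since $\Th(L_f)$ is invertible, this gives (1). The natural map $\Delta_f\otimes f^*E\to\Delta_f(E)$ is an equivalence for spheres, and both sides preserve colimits by (F1). This gives (2).

Let $C_i\in\SH(X)$ be the cofiber of $\gamma_i$. It is compact, its formation commutes with Tor-independent base change, and
\begin{equation}\label{eq:cone}
\Delta_i(M)\simeq i^!(C_i\otimes M),
\end{equation}
because $i^!i_*\simeq\mathrm{id}$. For proper $m$, the projection formula gives
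\[
n_*i'^!(m^*C_i\otimes M')\simeq i^!m_*(m^*C_i\otimes M')\simeq i^!(C_i\otimes m_*M').
\]
The rest of (3) holds because $i^!$ commutes with smooth base change, and hence by (F2) with limits of smooth base changes. For (4), we must show that $\map(i_*G,C_i)\simeq0$ for compact $G\in\SH(Z)$. By (F2) we may assume that $G$ is pulled back from some $Z_\lambda$. The spectrum in question is then the colimit of the spectra $\map(i_{\mu*}G_\mu,C_{i_\mu})$, which are zero.
\end{proof}

By (1), pure morphisms are closed under composition. Moreover, if any two of the conditions ``$g$ is pure'', ``$fg$ is pure'' and ``$g^!\Delta_f\simeq0$'' hold, then so does the third. We will use two known cases of absolute purity.

\begin{thm}[D\'eglise--Fasel--Jin--Khan \cite{DFJK21}]\label{thm:known}
Let $i\colon Z\to X$ be a closed immersion of regular schemes. Then $\Delta_i\otimes\Q\simeq0$. If $X$ is a scheme over a field, then $\Delta_i\simeq0$.
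\end{thm}
It follows that every lci morphism between regular schemes over a field is pure.

\section{Descent and completeness}
In this section we explain what motivic cohomology detects, and when that is everything. We then prove the first case of absolute purity in mixed characteristic.

\subsection{Descent from motivic cohomology}
Heard's descent theorem rests on the Wood equivalence $\KQ/\eta\simeq\KGL$. The spectra $\one/\eta$ and $\HZ$ agree only in their lowest homotopy sheaves, but this is enough for objects that are bounded below. The results of this subsection are known \cite{Lev13,Bac18,Man}. We include the arguments because we need the two steps separately.

\begin{prop}\label{prop:descent}
Let $k$ be a field, and let $M\in\SH(k)$ be bounded below. If $M\otimes\HZ\simeq0$, then $M/\eta\simeq0$.
\end{prop}
\begin{proof}
Over the prime field, $\one/\eta$ and $\HZ$ are connective, and both have Milnor $K$-theory as their zeroth homotopy module. By base change we obtain maps $\one/\eta\to\underline K^M\leftarrow\HZ$ over $k$ with $1$-connective fibers. Put $N=M/\eta$, and suppose that $N$ is $n$-connective. Then
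\[
\underline\pi_n(N)/\eta\cong\underline\pi_n(N\otimes\one/\eta)\cong\underline\pi_n(N\otimes\HZ)=0 .
\]
Since $\eta^2$ annihilates the homotopy sheaves of $N$, we get $\underline\pi_n(N)=0$. By induction $N$ is $n$-connective for all $n$, and so $N\simeq0$ by (F5).
\end{proof}

\begin{prop}\label{prop:complete}
Let $F$ be a field of finite \'etale cohomological dimension, and let $M\in\SH(F)$ be compact. Then $\Gamma(F,M)$ is $\eta$-complete.
\end{prop}
\begin{proof}
The field $F$ is not formally real, so $K^{MW}_{-1}(F)\cong W(F)$ is killed by a power of $2$. If $\ell$ is odd, then $\eta=0$ and there is nothing to prove.

Let $\ell=2$, so that $F$ does not have characteristic $2$. By (F4) we may assume that $F$ is perfect. Write $f_qM$ for the slice tower. Levine \cite[Thm.~4]{Lev13} shows that for a compact spectrum over such a field, the tower $\{\pi_{a,b}f_qM\}_q$ is pro-zero for all $a,b$ once the characteristic is inverted. Hence $\Gamma(F,M)\simeq\varprojlim_q\Gamma(F,M/f_qM)$. Being compact, $M$ is $c$-effective for some $c$. For $q\ge c$ the object $\Gm^{\otimes(q-c)}\otimes M/f_qM$ is $q$-effective, so every map from it to $M/f_qM$ is zero. Thus $\eta$ acts nilpotently on each term of the limit, and the limit is $\eta$-complete.
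\end{proof}

Combining the two steps recovers a form of Bachmann's conservativity theorem \cite{Bac18}.

\begin{cor}\label{cor:conservative}
Let $k$ be a field of finite \'etale cohomological dimension, and let $M\in\SH(k)$ be compact. If $M\otimes\HZ\simeq0$, then $M\simeq0$.
\end{cor}
\begin{proof}
Every test field $F$ has finite cohomological dimension. So $\Gamma(F,M)$ is $\eta$-complete by Proposition~\ref{prop:complete}, and $\eta$ acts invertibly on it by Proposition~\ref{prop:descent}. Now apply (F5).
\end{proof}

\subsection{Application to discrete valuation rings}
We cannot apply Corollary~\ref{cor:conservative} to $\Delta_i$, since we do not yet know that it is compact. For a discrete valuation ring, the following rigidity theorem serves as a substitute.

\begin{thm}[{Bachmann--{\O}stv\ae{}r \cite[Sec.~3]{BO22}}]\label{thm:rigidity}
Let $W$ be a henselian discrete valuation ring with residue field $F$, with $\ell$ invertible in $W$. For cellular $E\in\SH(W)$, the map $\Gamma(W,E/\ell)\to\Gamma(F,E/\ell)$ is an equivalence.
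\end{thm}

\begin{prop}\label{prop:dvr}
Let $V$ be a discrete valuation ring with residue field $k$. Then $i\colon\Spec k\to\Spec V$ is pure.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:known} we may assume that $V$ has mixed characteristic $(0,p)$, and it suffices to show that $M=\Delta_i/\ell$ is zero.

Let $W$ be any henselian discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$, residue field $F$, fraction field $K$ and closed point $i_W$. For $E\in\SH(\Z[1/\ell])$ put $\Phi_W(E)=\Gamma(F,\Delta_{i_W}(E))$. There are cofiber sequences
\begin{equation}\label{eq:two}
\begin{gathered}
\Gamma(F,i_W^!E)\longrightarrow\Gamma(W,E)\longrightarrow\Gamma(K,E),\\
\Gamma(F,\Sigma^{-2,-1}E)\longrightarrow\Gamma(F,i_W^!E)\longrightarrow\Phi_W(E).
\end{gathered}
\end{equation}
A smooth connected $k$-scheme lifts, after shrinking, to a smooth $V$-scheme. Let $W$ be the henselization of the lift at the generic point of its special fiber. Then Lemma~\ref{lem:formal}(3) gives $\Gamma(F,\Delta_i(E))\simeq\Phi_W(E)$. Every test field $F$ arises in this way.

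\emph{Step 1: $M$ is bounded below.} By Theorem~\ref{thm:rigidity} we have $\Gamma(W,\one/\ell)\simeq\Gamma(F,\one/\ell)$. By (F5), $\Gamma(F,\one/\ell)$ and $\Gamma(K,\one/\ell)$ are connective. So \eqref{eq:two} shows that $\Phi_W(\one/\ell)$ is $(-1)$-connective for all $W$, and hence $M$ is $(-1)$-connective.

\emph{Step 2: $M\otimes\HZ\simeq0$.} By Lemma~\ref{lem:formal}(2) and (F6), it is enough to show that $\Phi_W(\HZ/\ell)\simeq0$. In this step all cohomology has coefficients in $\Z/\ell$. Let $\partial$ be the boundary map of the first sequence in \eqref{eq:two}. The class $\gamma_{i_W}$ is pulled back along $\pi\colon\Spec W\to\A^1$ from the fundamental class of the origin. Up to a unit, the latter is the boundary of the tautological class in $H^{1,1}(\Gm)$. We identify $H^{*,*}(F)$ with $H^{*,*}(W)$ by Theorem~\ref{thm:rigidity}. Up to a unit, the first map in the second sequence is then $y\mapsto\partial([\pi]y)$. It therefore suffices to show that
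\[
H^{a,b}(W)\oplus H^{a-1,b-1}(W)\longrightarrow H^{a,b}(K),\qquad (x,y)\longmapsto x+[\pi]y,
\]
is bijective. For $a>b$ all three groups vanish. For $a\le b$ all three agree with \'etale cohomology, by (F6) and because both theories take the same values on $W$ and $F$. The claim is then the classical computation of the Galois cohomology of a henselian discretely valued field.

\emph{Step 3: completeness.} Proposition~\ref{prop:descent} now gives $M/\eta\simeq0$. This holds for every $V$, and in particular for $V=W$. So $\eta$ acts invertibly on $\Phi_W(\one/\ell)$ for every $W$.

Suppose that $K$ has finite transcendence degree over $\Q$. Then $F$ has finite transcendence degree over $\F_p$, and $K$ contains the henselization of $\Q$ at $p$. Hence both fields have finite cohomological dimension. By \eqref{eq:two}, Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:complete}, the graded spectrum $\Phi_W(\one/\ell)$ is $\eta$-complete. It is therefore zero.

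In general, let $K_\lambda$ run through the algebraic closures in $K$ of the finitely generated subfields containing $\pi$. Each $W_\lambda=W\cap K_\lambda$ is a henselian discrete valuation ring with uniformizer $\pi$, and $W$ is their filtered union. By \eqref{eq:cone} and (F2) we get $\Phi_W(\one/\ell)\simeq\varinjlim\Phi_{W_\lambda}(\one/\ell)\simeq0$. Thus $M\simeq0$ by (F5).
\end{proof}

\section{Duality over a Dedekind scheme}
In this section we extend Proposition~\ref{prop:dvr} to the regular schemes supplied by Gabber's alteration theorem. There are enough of these to generate $\SH$, and duality follows.

\subsection{Monomial hypersurfaces}
Let $V$ be a discrete valuation ring with uniformizer $\pi$, residue field $k$, and fraction field of characteristic zero. Put $S=\Spec V$. For $a\in\Z_{\ge0}^r$ and $b\in\Z^s$, we consider the \emph{monomial hypersurface}
\[
Y(a,b)=\{u_1^{b_1}\cdots u_s^{b_s}\,t_1^{a_1}\cdots t_r^{a_r}=\pi\}\subseteq(\Gm^s\times\A^r)_S .
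\]
The next proof reduces to finitely many closed points and then argues globally, a device that goes back to Deligne \cite{Del77}.

\begin{prop}\label{prop:monomial}
The scheme $Y=Y(a,b)$ is pure over $S$.
\end{prop}
\begin{proof}
Let $\iota$ be the inclusion of $Y$ into the smooth $S$-scheme $\Gm^s\times\A^r$. We must show that $\Delta_\iota\simeq0$. The generic fiber of $Y$ is smooth, so $\Delta_\iota$ is supported on the special fiber. If $a=0$, and in particular if $r=0$, the special fiber is empty. So we assume that $a_1>0$, and argue by induction on $r$, for all $V$, $\pi$ and $s$ at once. Where $t_j$ is invertible it can be counted among the variables $u$. By induction, $\Delta_\iota$ is therefore supported on $O=(\Gm^s\times\{0\})_k$.

\emph{Step 1: reduction to $s=0$.} Let $G=\Gm^s$ act on $\Gm^s\times\A^r$ by
\[
\lambda\cdot(u,t)=(\lambda_1^{a_1}u_1,\dots,\lambda_s^{a_1}u_s,\ \lambda^{-b}t_1,t_2,\dots,t_r).
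\]
This preserves $Y$. By Lemma~\ref{lem:formal}(3), the pullbacks of $\Delta_\iota$ along the action and the projection $G\times Y\to Y$ are equivalent. For $y\in O$, the action sends the generic point of $G\times\{y\}$ to the generic point $\xi$ of $O$. So if $\xi^*\Delta_\iota\simeq0$, then $y^*\Delta_\iota$ vanishes over $k(y)(\lambda_1,\dots,\lambda_s)$, and hence vanishes by (F5). By (F3) it is thus enough to treat $\xi$.

Let $V'$ be the localization of $V[u_1^{\pm1},\dots,u_s^{\pm1}]$ at the prime $(\pi)$. The base change of $Y\to\Gm^s$ to $V'$ contains $\xi$, and it is the hypersurface $t^a=\pi'$ for the uniformizer $\pi'=\pi u^{-b}$ of $V'$. By Lemma~\ref{lem:formal}(3) we may therefore assume that $s=0$.

\emph{Step 2: compactification.} Cut the fan of $(\mathbb P^1)^r$ down to the half-space $\langle a,-\rangle\ge0$. The positive orthant is a smooth cone of the resulting fan, so there is a smooth subdivision which still contains it \cite[Thm.~11.1.9]{CLS11}. This defines a smooth toric $S$-scheme $P\supseteq\A^r$ on which $t^a$ extends to a proper map $m\colon P\to\A^1_S$. Let $\sigma\colon S\to\A^1_S$ be the section given by $\pi$, and form the Tor-independent pullback
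\[
\xymatrix{
\overline Y\ar[r]^{\bar\iota}\ar[d]_{h}&P\ar[d]^m\\
S\ar[r]^-\sigma&\A^1_S .
}
\]
A point of $P$ outside the finitely many torus-fixed sections lies in a chart $\Gm^{r-r'}\times\A^{r'}$ with $r'<r$, on which $m$ is a monomial. By induction, $\Delta_{\bar\iota}$ is supported on finitely many $k$-rational points. Its vanishing can therefore be checked after applying $h_*$, and $h_*\Delta_{\bar\iota}\simeq\Delta_\sigma(m_*\one)$ by Lemma~\ref{lem:formal}(3).

\emph{Step 3: $\Delta_\sigma(m_*\one)\simeq0$.} By localization, $m_*\one=m_!\one$ is a finite extension of the objects $(m|_T)_!\one$, where $T$ runs through the torus orbits of $P$. Each $T$ is a split torus. The map $m|_T$ is either constant with value $0$ or $1$, or it is the $n$-th power of a coordinate for some $n\ge1$ and a suitable choice of coordinates. The $!$-pushforward of $\one$ along the projection from a split torus is a sum of spheres. Hence $m_*\one$ lies in the thick subcategory generated by the bigraded suspensions of
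\[
0_*\one,\qquad 1_*\one,\qquad [n]_*\one\quad(n\ge1).
\]
Here $0$ and $1$ are the constant sections, and $[n]\colon\A^1_S\to\A^1_S$ is the $n$-th power map. We apply Lemma~\ref{lem:formal}(3) to each of these proper maps.

The pullback of $\sigma$ along $1$ is empty. Its pullback along $0$ is the closed point $i\colon\Spec k\to S$, which is pure by Proposition~\ref{prop:dvr}. Its pullback along $[n]$ is
\[
\sigma_n\colon S_n=\Spec V[w]/(w^n-\pi)\longrightarrow\A^1_S .
\]
The scheme $S_n$ is the spectrum of a discrete valuation ring and is generically \'etale over $S$. So $\Delta_{\sigma_n}$ is supported at the closed point $e\colon\Spec k\to S_n$. Both $e$ and $\sigma_ne=0\circ i$ are pure, by Proposition~\ref{prop:dvr}. Lemma~\ref{lem:formal}(1) gives $e^!\Delta_{\sigma_n}\simeq0$, and so $\Delta_{\sigma_n}\simeq0$. Thus $\Delta_\sigma(-)$ vanishes on all the generators, and hence on $m_*\one$.
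\end{proof}

\subsection{Alterations}
For the rest of this section, $S$ is an excellent connected regular scheme of dimension at most one whose function field has characteristic zero.

\begin{thm}[{Gabber \cite[Thms.~2.1 and 2.4]{IT14}}]\label{thm:gabber}
Let $q$ be a prime invertible on $S$, and let $T$ be an integral $S$-scheme of finite type. There is a projective, surjective, generically finite morphism $Y\to T$ of degree prime to $q$, with $Y$ integral, regular, and quasi-projective over $S$.

If $\dim S=1$ and $T$ dominates $S$, one can also arrange the following. The map $Y\to S$ factors through the normalization $S'$ of $S$ in a finite extension of its function field. The map $Y\to S'$ is smooth outside finitely many closed fibers. Along such a fiber, over $s'\in S'$, it is \'etale locally isomorphic to a monomial hypersurface over $\mathcal O_{S',s'}$ in which some exponent is invertible in $k(s')$.
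\end{thm}

Pullback along an \'etale cover need not be conservative on $\SH$, so Proposition~\ref{prop:monomial} does not apply to $Y$ directly. We use the \'etale charts only to check that a certain Zariski local map is smooth. This is the usual chart criterion of logarithmic geometry.

\begin{prop}\label{prop:alteration}
In Theorem~\ref{thm:gabber}, one can choose $Y$ to be pure over $S$.
\end{prop}
\begin{proof}
If $S$ is a point, use Theorem~\ref{thm:known}. If $T$ lies over a closed point $s$ of a one-dimensional $S$, then $Y\to s$ is pure by Theorem~\ref{thm:known} and $s\to S$ is pure by Proposition~\ref{prop:dvr}. So suppose that $\dim S=1$ and that $T$ dominates $S$.

The map $\nu\colon S'\to S$ is finite and generically \'etale, so $\Delta_\nu$ is supported on finitely many closed points. Let $e\colon s'\to S'$ be one of them, lying over $s$. Both $e$ and the composite $s'\to s\to S$ are pure, so $e^!\Delta_\nu\simeq0$. Hence $\nu$ is pure, and it remains to treat $f\colon Y\to S'$.

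The reduced fibers of $f$ are normal crossings divisors. After blowing up their strata in order of increasing dimension, we may assume that they have strict normal crossings \cite[7.2]{dJ96}. In a monomial chart, these blow-ups are pulled back from blow-ups of the ambient toric scheme along orbit closures. So the result again has monomial charts, defined by the same character of the torus. The condition on the exponents says that this character is not divisible by the residue characteristic, and so it is preserved too.

By (F3), it suffices to show that $y^*\Delta_f\simeq0$ for a point $y$ in one of the exceptional fibers. We localize $S'$ at $f(y)$, and let $\pi$ be the uniformizer in a monomial chart at $y$. On a Zariski neighborhood of $y$, which we again call $Y$, write $\pi=v\,t_1^{a_1}\cdots t_r^{a_r}$. Here $v$ is a unit, and the $t_j$ define the components of the fiber through $y$. Consider the map
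\[
\phi\colon Y\times\Gm^r\longrightarrow Y(a,1)=\{u\,t^a=\pi\},\qquad
(z,\lambda)\longmapsto\bigl(v(z)\lambda^{-a},\ \lambda_1t_1(z),\dots,\lambda_rt_r(z)\bigr).
\]
We claim that $\phi$ is smooth along $\{y\}\times\Gm^r$. This assertion is \'etale local on $Y$. Multiplying the $t_j$ by units only changes $\phi$ by an automorphism of $Y\times\Gm^r$ over $Y$. So we may assume that $Y$ is the product of an affine space with $Y(a,b)$, that the $t_j$ are its coordinates, and that $v=u^b$. (Any coordinate of the chart that is nonzero at $y$ is counted among the $u_j$.) In the coordinates $t_j'=\lambda_jt_j$, the map $\phi$ is then a base change of the product of a linear projection and the character
\[
\Gm^s\times\Gm^r\longrightarrow\Gm,\qquad(u,\lambda)\longmapsto u^b\lambda^{-a}.
\]
This character is smooth, because one of its exponents is invertible. This proves the claim.

By Proposition~\ref{prop:monomial}, an open neighborhood $U$ of $(y,1)$ in $Y\times\Gm^r$ is pure over $S'$. The projection $U\to Y$ is smooth, so $\Delta_f$ pulls back to zero on $U$ by Lemma~\ref{lem:formal}(1). The points $(y,1)$ and $y$ have the same residue field, and hence $y^*\Delta_f\simeq0$.
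\end{proof}

\subsection{Constructibility and duality}
For $f\colon X\to S$ of finite type, put $\omega_X=f^!\one_S$ and $D_X=\iHom(-,\omega_X)$. Given Proposition~\ref{prop:alteration}, the next proof follows the pattern of \cite{Ayo07}, \cite[Sec.~4.4]{CD19} and \cite{BD17}. The generic splitting of alterations comes from Riou's appendix to \cite{LYZ19}.

\begin{thm}\label{thm:duality}
Let $X$ be of finite type over $S$, and let $M\in\SH(X)$ be compact. Then $D_XM$ is compact, and $M\to D_XD_XM$ is an equivalence. In particular $\omega_X$ is compact. On $S$-schemes of finite type, all six operations preserve compact objects.
\end{thm}
\begin{proof}
If $\ell$ is odd, the eigenvalues of $\langle-1\rangle$ split $\SH$ as $\SH^+\times\SH^-$, compatibly with the six operations, and we treat the factors separately. Thus let $(\mathcal D,q)$ be $(\SH,2)$ if $\ell=2$, and either $(\SH^+,\ell)$ or $(\SH^-,2)$ if $\ell$ is odd. Since $\SH^-$ vanishes on $\F_2$-schemes, in the last case we may replace $S$ by $S[1/2]$. So $q$ is invertible on $S$ in all cases. We write $\one$ for the unit of $\mathcal D$.

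\emph{Step 1: splitting.} Let $g\colon\Spec L\to\Spec F$ be a field extension of finite degree prime to $q$. We claim that $\one\to g_*\one$ has a retraction in $\mathcal D(F)$. By (F4) we may assume that $L/F$ is separable. For $\alpha\in L^\times$, the composite
\[
\one\longrightarrow g_*\one\xrightarrow{\langle\alpha\rangle}g_*\one\xrightarrow{\gamma_g}\one
\]
is the class in $GW(F)$ of the form $(x,y)\mapsto\Tr_{L/F}(\alpha xy)$ \cite[Sec.~5]{Hoy14}. In the three cases, the endomorphism ring of $\one$ is $GW(F)_{(2)}$, $\Z_{(\ell)}$ and $W(F)_{(\ell)}$ respectively. In the first two, any form of rank prime to $q$ is a unit. In the third the degree is odd, and Scharlau's transfer provides an $\alpha$ for which the form is Witt equivalent to $\langle1\rangle$ \cite[Ch.~VII]{Lam05}. This proves the claim.

\emph{Step 2: generation.} Let $\mathcal P\subseteq\mathcal D(X)$ be the thick subcategory generated by the objects $\Sigma^{a,b}g_*\one$, where $g\colon Y\to X$ is proper and $Y$ is pure over $S$. We claim that $h_!\one\in\mathcal P$ for every $h\colon T\to X$ of finite type. The bigraded suspensions of these objects form a set of compact generators, so $\mathcal P$ will then contain every compact object.

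We use induction on the maximum $d(T)$ of the numbers $\trdeg(k(t)/k(s))+\dim\overline{\{s\}}$, where $t\in T$ has image $s\in S$. The case of empty $T$ is trivial. For integral $T$, the dimension formula shows that the maximum is attained only at the generic point. By localization and induction we may assume that $T$ is integral, and we may freely pass between $T$ and its dense open subschemes. By Nagata's theorem we may then assume that $h$ is proper.

Choose $g\colon Y\to T$ as in Proposition~\ref{prop:alteration}. By Step 1 and (F2), there is a dense open $U\subseteq T$ over which $\one$ is a retract of $g_*\one$. So $(h|_U)_!\one$ is a retract of $(hg|_{g^{-1}U})_!\one$. The latter lies in $\mathcal P$, because $(hg)_*\one\in\mathcal P$ and $d(Y\smallsetminus g^{-1}U)<d(Y)=d(T)$. This proves the claim.

\emph{Step 3: duality.} For proper $g\colon Y\to X$ there is an equivalence $D_Xg_*\simeq g_*D_Y$, compatible with the biduality maps. If $Y$ is pure over $S$, then $\omega_Y$ is invertible. Hence $D_X(g_*\one)\simeq g_*\omega_Y$ is compact, and $g_*\one$ satisfies biduality. By Step 2, the same is true for all compact objects.

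Finally, for a morphism $h$ of $S$-schemes of finite type we have the formal equivalences
\[
h^!D\simeq Dh^*,\qquad h_*D\simeq Dh_!,\qquad\iHom(A,DB)\simeq D(A\otimes B).
\]
Every compact object is the dual of a compact object, so the last assertion follows from (F1).
\end{proof}

\section{Absolute purity for the sphere spectrum}
We now prove the main theorem. We begin with schemes of finite type over the integers, where the results of the last two sections combine, and then pass to the limit.

\subsection{Arithmetic schemes}
The retraction in the following proof is Gabber's \cite{Rio14}, carried out in motivic cohomology.

\begin{prop}\label{prop:arithmetic}
Every regular affine scheme $X$ of finite type over $S=\Spec\Z[1/\ell]$ is pure over $S$.
\end{prop}
\begin{proof}
Let $f\colon X\to S$ be the structure map. We may assume that $X$ is connected. If $X$ does not dominate $S$, then it is smooth over some $\F_p$, and Proposition~\ref{prop:dvr} applies. Otherwise, choose $g\colon Y\to X$ as in Proposition~\ref{prop:alteration} with $q=\ell$. Then $g$ is lci and generically \'etale, so $L_g$ has rank zero.

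\emph{Step 1: the degree of $g$.} The orientation of $\HZ$ gives a $g^*\HZ$-linear equivalence $g^*\HZ\simeq g^*\HZ\otimes\Th(L_g)$. Using it, we form the composite
\[
\delta\colon\HZ\longrightarrow g_*g^*\HZ\simeq\HZ\otimes g_*\Th(L_g)\xrightarrow{\ \HZ\otimes\gamma_g\ }\HZ .
\]
This is multiplication by an element of $H^{0,0}(X,\Z_{(\ell)})$. Its restriction to a point $x$ is an element $\delta(x)\in\Z_{(\ell)}$. By (F6), the reduction of $\delta(x)$ modulo $\ell$ is the value at $x$ of a class in $H^0_{\et}(X,\Z/\ell)$, so it does not depend on $x$. At the generic point, $\delta(x)$ is the transfer of a unit of $H^{0,0}(k(Y),\Z_{(\ell)})=\Z_{(\ell)}$. It is thus a unit times the degree of $g$. Hence every $\delta(x)$ is a unit, and $\delta$ is an equivalence by (F3).

\emph{Step 2: $\HZ\otimes\Delta_f\simeq0$.} Define endofunctors of $\SH(X)$ by
\[
I(M)=\HZ\otimes M,\qquad P(M)=\HZ\otimes g_*(\Th(L_g)\otimes g^*M),\qquad Q(M)=\HZ\otimes g_*g^!M .
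\]
There are natural transformations $I\xrightarrow{u}P\xrightarrow{v}Q\xrightarrow{w}I$. Here $u$ comes from the map $\HZ\to\HZ\otimes g_*\Th(L_g)$ of Step 1 and the projection formula, $v$ comes from $\pur_g$, and $w$ is the counit. By the definition of $\pur_g$, the composite $wvu$ at $M$ is $\delta\otimes M$, which is an equivalence.

Write $\alpha\colon A\to\omega_X$ for $\pur_f(\one)$, so that $A=\Th(L_f)$. The map
\[
e=Q(\alpha)\circ v_A=v_{\omega_X}\circ P(\alpha)
\]
is $\HZ\otimes g_*\pur_{fg}(\one)$. It is an equivalence because $Y$ is pure over $S$. By naturality the diagram
\[
\xymatrix@C=3em{
I(A)\ar[r]^{u}\ar[d]_{I(\alpha)}&P(A)\ar[r]^{wv}\ar[d]^{e}&I(A)\ar[d]^{I(\alpha)}\\
I(\omega_X)\ar[r]^{vu}&Q(\omega_X)\ar[r]^{w}&I(\omega_X)
}
\]
commutes, and both horizontal composites are equivalences. The left square shows that $I(\alpha)$ is a split monomorphism, and the right square shows that it is a split epimorphism. So $\HZ\otimes\Delta_f\simeq0$.

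\emph{Step 3: descent.} By Theorem~\ref{thm:duality}, the object $\Delta_f$ is compact. Let $x\in X$. If $k(x)$ has characteristic zero, then $f$ is smooth near $x$, and so $x^*\Delta_f\simeq0$. Otherwise $k(x)$ is finitely generated over a finite field, and hence has finite cohomological dimension. Then $x^*\Delta_f\simeq0$ by Step 2 and Corollary~\ref{cor:conservative}. We conclude by (F3).
\end{proof}

\subsection{Regular schemes}
We now drop the standing conventions on $\ell$.

\begin{thm}\label{thm:main}
Let $i\colon Z\to X$ be a closed immersion of regular schemes, and let $\Lambda\subseteq\Q$ be a subring in which every positive residue characteristic of $Z$ is invertible. Then $\pur_i(E\otimes\Lambda)$ is an equivalence for every cellular $E\in\SH(X)$.
\end{thm}
\begin{proof}
The proof of Lemma~\ref{lem:formal}(2) works with any coefficients, so we may take $E=\one$. The rational statement holds for all regular pairs \cite{DFJK21}. It remains to localize at a prime $\ell$ that is not invertible in $\Lambda$. Such an $\ell$ is invertible on $Z$, so we may replace $X$ by the open neighborhood $X[1/\ell]$ of $Z$. We are then in the setting of the previous sections.

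Suppose first that $X$ is affine and of finite type over $\Z[1/\ell]$. Then $X$ and $Z$ are both pure over $\Z[1/\ell]$ by Proposition~\ref{prop:arithmetic}, so $i$ is pure by Lemma~\ref{lem:formal}(1). The regular locus of a scheme of finite type over $\Z$ is open. So Lemma~\ref{lem:formal}(3) extends this to the case where $X$ is local and essentially of finite type over $\Z[1/\ell]$.

In general, (F3) and Lemma~\ref{lem:formal}(3) allow us to assume that $X=\Spec R$ for a regular local ring $(R,\mathfrak m)$. Then $Z$ is cut out by elements $t_1,\dots,t_c$ that are linearly independent in $\mathfrak m/\mathfrak m^2$. By a theorem of Popescu \cite{Pop19}, $R$ is a filtered colimit of regular local rings $(R_\lambda,\mathfrak m_\lambda)$ that are essentially of finite type over $\Z$. After localizing them, we may assume that the maps $R_\lambda\to R$ are local. We may also assume that the $t_j$ lift compatibly to all $R_\lambda$. The lifts are linearly independent in $\mathfrak m_\lambda/\mathfrak m_\lambda^2$, so they form a regular sequence with regular quotient. The closed immersions that they define are pure by the previous paragraph, and they satisfy the hypotheses of Lemma~\ref{lem:formal}(4). Hence $i$ is pure.
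\end{proof}

\begin{cor}\label{cor:chow}
Let $X$ be regular and quasi-projective over a discrete valuation ring $V$ of mixed characteristic $(0,p)$. Then $H^{a,b}(X,\Z[1/p])\cong\CH^b(X,2b-a)[1/p]$.
\end{cor}
\begin{proof}
We may assume that $X$ is connected. Choose a closed immersion $i\colon X\to P$ of codimension $c$, with $P$ smooth over $V$. For each prime $\ell\ne p$ the spectrum $\HZ_{(\ell)}$ is cellular over $P$, so Theorem~\ref{thm:main} shows that $\pur_i(\HZ[1/p])$ is an equivalence. Together with the orientation, this gives
\[
H^{a,b}(X,\Z[1/p])\cong H_X^{a+2c,\,b+c}(P,\Z[1/p]).
\]
By (F6), the right side is computed by the fiber of the restriction map from the cycle complex of $P$ to that of $P\smallsetminus X$. Levine's localization theorem \cite{Lev01} identifies this fiber with the cycle complex of $X$ in codimension $b$.
\end{proof}

\begin{rem}
Taking $a=2b$ transports the cup product to $\CH^*(X)[1/p]$. With rational coefficients, products on the Chow groups of regular schemes go back to Gillet and Soul\'e \cite{GS87}.
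\end{rem}

\begin{thebibliography}{DFJK21}

\bibitem[Ayo07]{Ayo07} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II}, Ast\'erisque \textbf{314}, \textbf{315} (2007).

\bibitem[Bac18]{Bac18} T.~Bachmann,\emph{On the conservativity of the functor assigning to a motivic spectrum its motive}, Duke Math. J. \textbf{167} (2018), 1525--1571.

\bibitem[BD17]{BD17} M.~Bondarko and F.~D\'eglise, \emph{Dimensional homotopy $t$-structures in motivic homotopy theory}, Adv. Math. \textbf{311} (2017), 91--189.

\bibitem[BH21]{BH21} T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque \textbf{425} (2021).

\bibitem[B{\O}22]{BO22} T.~Bachmann and P.~A. {\O}stv\ae{}r, \emph{Topological models for stable motivic invariants of regular number rings}, Forum Math. Sigma \textbf{10} (2022).

\bibitem[CD16]{CD16} D.-C. Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. \textbf{152} (2016), 556--666.

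\bibitem[CD19]{CD19} D.-C. Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer Monographs in Mathematics, Springer, 2019.

\bibitem[CHN]{CHN} B.~Calm\`es, Y.~Harpaz, and D.~Nardin, \emph{A motivic spectrum representing hermitian $K$-theory}, arXiv:2402.15136.

\bibitem[CLS11]{CLS11} D.~Cox, J.~Little, and H.~Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics, vol.~124, Amer. Math. Soc., 2011.

\bibitem[D\'eg18]{Deg18} F.~D\'eglise, \emph{Orientation theory in arithmetic geometry}, $K$-Theory: Proceedings of the International Colloquium (Mumbai, 2016), Hindustan Book Agency, 2018, pp.~239--347.

\bibitem[Del77]{Del77} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, Cohomologie \'etale (SGA $4\frac12$), Lecture Notes in Mathematics, vol.~569, Springer, 1977.

\bibitem[DFJK21]{DFJK21} F.~D\'eglise, J.~Fasel, F.~Jin, and A.~A. Khan, \emph{On the rational motivic homotopy category}, J. \'Ec. polytech. Math. \textbf{8} (2021), 533--583.

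\bibitem[dJ96]{dJ96} A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem[DJK21]{DJK21} F.~D\'eglise, F.~Jin, and A.~A. Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. \textbf{23} (2021), 3935--3993.

\bibitem[EK20]{EK20} E.~Elmanto and A.~A. Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. \textbf{120} (2020), 28--38.

\bibitem[Fuj02]{Fuj02} K.~Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Algebraic geometry 2000, Azumino, Adv. Stud. Pure Math., vol.~36, 2002, pp.~153--183.

\bibitem[GS87]{GS87} H.~Gillet and C.~Soul\'e, \emph{Intersection theory using Adams operations}, Invent. Math. \textbf{90} (1987), 243--277.

\bibitem[Hea]{Hea} D.~Heard, \emph{The homotopy limit problem and the cellular Picard group of Hermitian $K$-theory}, arXiv:1705.02810.

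\bibitem[Hoy14]{Hoy14} M.~Hoyois, \emph{A quadratic refinement of the Grothendieck--Lefschetz--Verdier trace formula}, Algebr. Geom. Topol. \textbf{14} (2014), 3603--3658.

\bibitem[Hoy15]{Hoy15} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015), 173--226.

\bibitem[IT14]{IT14} L.~Illusie and M.~Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque \textbf{363--364} (2014).

\bibitem[Lam05]{Lam05} T.~Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics, vol.~67, Amer. Math. Soc., 2005.

\bibitem[Lev01]{Lev01} M.~Levine, \emph{Techniques of localization in the theory of algebraic cycles}, J. Algebraic Geom. \textbf{10} (2001), 299--363.

\bibitem[Lev13]{Lev13} M.~Levine, \emph{Convergence of Voevodsky's slice tower}, Doc. Math. \textbf{18} (2013), 907--941.

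\bibitem[LYZ19]{LYZ19} M.~Levine, Y.~Yang, and G.~Zhao, \emph{Algebraic elliptic cohomology theory and flops I}, with an appendix by J.~Riou, Math. Ann. \textbf{375} (2019), 1823--1855.

\bibitem[Man]{Man} L.~Mantovani, \emph{Localizations and completions in motivic homotopy theory}, arXiv:1810.04134.

\bibitem[Mor05]{Mor05} F.~Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005), 1--68.

\bibitem[Mor12]{Mor12} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Mathematics, vol.~2052, Springer, 2012.

\bibitem[MV99]{MV99} F.~Morel and V.~Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{90} (1999), 45--143.

\bibitem[Pop19]{Pop19} D.~Popescu, \emph{On a question of Swan}, with an appendix by K.~\v{C}esnavi\v{c}ius, Algebr. Geom. \textbf{6} (2019), 716--729.

\bibitem[Rio14]{Rio14} J.~Riou, \emph{Expos\'e XVI. Classes de Chern, morphismes de Gysin, puret\'e absolue}, Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque \textbf{363--364} (2014).

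\bibitem[Spi18]{Spi18} M.~Spitzweck, \emph{A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr. \textbf{157} (2018).

\bibitem[Voe11]{Voe11} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011), 401--438.

\end{thebibliography}
\end{document}
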